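\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title[Smoothing orbit equivalences]{Smoothing orbit equivalences of Anosov flows and smooth rigidity of Anosov bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an orbit equivalence between Anosov flows whose stable and unstable bundles have rank at most $3$ is a uniform limit of diffeomorphisms which keep the two hyperbolic splittings transverse. This covers all Anosov flows in dimension at most $5$. The result also holds for Anosov diffeomorphisms and in families. It follows that, in this range, a bundle with fiberwise Anosov flows is determined as a \emph{smooth} bundle by its monodromy, which turns topological triviality theorems of Farrell and Gogolev into smooth ones. It also follows that no exotic $4$-torus carries an Anosov diffeomorphism, and that every self orbit equivalence of such a flow is isotopic to a partially hyperbolic diffeomorphism.
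\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that orbit equivalences of Anosov flows can be smoothed when the stable and unstable bundles have rank at most three. Manifolds are closed and connected, and manifolds, flows and diffeomorphisms are $C^\infty$. An orbit equivalence is a homeomorphism taking oriented orbits to oriented orbits.

We need two definitions for the statement. Let $TM=E^s\oplus E^c\oplus E^u$ be the splitting of an Anosov flow $g^t$, with $E^c$ the flow direction. For $I\subset\{s,c,u\}$ put $E^I=\bigoplus_{*\in I}E^*$. Objects attached to a second flow $\bar g^t$ on $\bar M$ carry a bar. We call a diffeomorphism $H\colon M\to\bar M$ \emph{transverse} if
\[
DH(E^I)\oplus \bar E^{\{s,c,u\}\setminus I}=T\bar M\qquad\text{for every } I\subset\{s,c,u\}.
\]
For Anosov diffeomorphisms we use the same definition with $E^c=0$. An \emph{Anosov bundle} is a smooth fiber bundle $p\colon\cM\to X$ over a connected finite simplicial complex whose fibers $M_b$ carry Anosov flows $g^t_b$, depending continuously on $b\in X$ in the $C^\infty$ topology.

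\begin{theorem}\label{thm_main}
Consider Anosov flows with $\dim E^s\le 3$ and $\dim E^u\le3$.
\begin{enumerate}
\item Every orbit equivalence between two such flows is a uniform limit of transverse diffeomorphisms.
\item Let $h\colon\cM\to\bar\cM$ be a homeomorphism between two Anosov bundles over $X$ with such fibers. Suppose that $h$ covers the identity and is an orbit equivalence on each fiber. Then $h$ is a uniform limit of isomorphisms of smooth bundles which are transverse on each fiber.
\item Both statements also hold for topological conjugacies between Anosov diffeomorphisms with $\dim E^s\le3$ and $\dim E^u\le 3$.
\end{enumerate}
\end{theorem}

\begin{rem}\label{rem_isotopy}
The hypothesis holds for every Anosov flow in dimension at most $5$, for every Anosov diffeomorphism in dimension at most $4$, and for geodesic flows of negatively curved $4$-manifolds. Neither transitivity nor orientability is assumed. Since homeomorphism groups are locally contractible \cite{EK71}, a close enough approximation is isotopic to the given orbit equivalence.
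\end{rem}

Our first application is to the rigidity of Anosov bundles. A bundle is \emph{homotopically} (\emph{topologically}, \emph{smoothly}) \emph{trivial} if it admits a map to $M$ whose restrictions to the fibers form a continuous family of homotopy equivalences (homeomorphisms, diffeomorphisms).

\begin{theorem*}[{Farrell--Gogolev \cite[Theorem 4.2]{FG16}}]
A homotopically trivial Anosov bundle whose fiberwise flows are transitive and have no freely homotopic periodic orbits is topologically trivial.
\end{theorem*}

Barthelm\'e and Gogolev \cite{BG} removed the condition on free homotopy for $3$-dimensional fibers. They also observed that, for Haken or hyperbolic fibers, smooth triviality follows from $3$-manifold topology alone. No such argument is available in higher dimensions, and in high dimensions there are Anosov bundles over spheres which are not smoothly trivial \cite{FG16}. We show that the dynamics does determine the smooth bundle in the range of Theorem~\ref{thm_main}.

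Let $\Gamma(g)$ be the group of self orbit equivalences of $g^t$, modulo those of the form $x\mapsto g^{a(x)}(x)$ with $a$ continuous. By structural stability, an Anosov bundle has a \emph{monodromy} $\pi_1(X,b)\to\Gamma(g_b)$.

\begin{corollary}\label{cor_bundles}
Consider Anosov bundles over $X$ with $\dim E^s\le3$ and $\dim E^u\le3$, for instance with fibers of dimension at most $5$. If an orbit equivalence between the fibers of two such bundles over a base point conjugates their monodromies, then they are isomorphic as smooth bundles. In particular, such a bundle is smoothly trivial in each of the following cases:
\begin{enumerate}
\item $X$ is simply connected;
\item the hypotheses of the Farrell--Gogolev theorem hold.
\end{enumerate}
The first assertion and case (1) also hold for fiberwise Anosov diffeomorphisms, with $\Gamma$ replaced by the group of self conjugacies.
\end{corollary}

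The next application concerns smooth structures. Farrell and Jones \cite{FJ78} constructed Anosov diffeomorphisms on exotic tori of high dimension. This cannot be done in dimension four, whether or not exotic $4$-tori exist.

\begin{corollary}\label{cor_exotic}
\leavevmode
\begin{enumerate}
\item Suppose that $M$ is homeomorphic to an infranilmanifold and carries an Anosov diffeomorphism with $\dim E^s\le3$ and $\dim E^u\le3$. Then $M$ is diffeomorphic to an infranilmanifold. In particular, a smooth manifold which is homeomorphic to $\mathbb T^4$ and carries an Anosov diffeomorphism is diffeomorphic to $\mathbb T^4$.
\item Negatively curved $4$-manifolds with isomorphic fundamental groups have diffeomorphic unit tangent bundles. If a homotopically trivial bundle over $X$ has negatively curved $4$-dimensional fibers, with metrics varying continuously in the $C^\infty$ topology, then its fiberwise unit tangent bundle is smoothly trivial.
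\end{enumerate}
\end{corollary}

Finally, transversality has dynamical consequences.

\begin{corollary}\label{cor_dynamics}
Assume that $\dim E^s\le3$ and $\dim E^u\le3$.
\begin{enumerate}
\item Every self orbit equivalence of an Anosov flow is isotopic to a partially hyperbolic diffeomorphism with one-dimensional center.
\item If two Anosov diffeomorphisms $f$ and $\bar f$ are topologically conjugate, then there is a diffeomorphism $H$ such that, for all large $N$, $f^N$ and $H^{-1}\bar f^NH$ are joined by a path of Anosov diffeomorphisms.
\end{enumerate}
\end{corollary}

The closest earlier work is in dimension three. Bowden and Massoni \cite{BM25} gave a smoothing scheme for conjugacies between codimension one foliations of $3$-manifolds, and applied it to Anosov flows with orientable foliations. In an appendix to that paper, Barthelm\'e, Fenley and Potrie used it to realize self orbit equivalences by partially hyperbolic diffeomorphisms, which answers a question from \cite{BFP23}. Our notion of transverse diffeomorphism is a symmetric form of the one introduced by Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP20}, and the cone arguments in Corollary~\ref{cor_dynamics} follow theirs. Gu and Shi \cite{GS26} proved that the transitive Anosov flows in a $3$-dimensional orbit equivalence class can be connected by paths of Anosov flows. Corollary~\ref{cor_dynamics}(2) is a higher dimensional statement of that kind, with the loss of a power.

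Our proof has two steps. We first smooth $h$ along the unstable leaves and, separately, along the stable leaves. This uses smoothing theory in dimensions at most three, and it is the only place where the ranks matter. The two smoothings are unrelated and need not be diffeomorphisms. We then combine them by a boundary value problem, as in the proof of the shadowing lemma. The orbit of $H(x)$ is required to match the unstable smoothing in the distant future and the stable smoothing in the distant past. Hyperbolicity forces $H$ to be a transverse diffeomorphism. Smoothing theory is never applied to $M$ itself, which is why dimension four is no exception.

\begin{rem}
By the examples of \cite{FJ78,FG16}, some bound on the ranks is needed. We do not know whether $3$ can be replaced by $4$. We also do not remove the condition on free homotopy from the Farrell--Gogolev theorem in dimensions above three.
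\end{rem}

\section{Smoothing along the leaves}

We work throughout with bundles and a map $h\colon\cM\to\bar\cM$ as in Theorem~\ref{thm_main}(2). Part (1) is the case where $X$ is a point. Maps between total spaces cover the identity of $X$, and all tangent spaces and derivatives are taken along the fibers. A map is \emph{smooth} if it is $C^\infty$ on each fiber and all its derivatives are continuous on the total space.

We write $W^s,W^u$ for the strong foliations, $W^{cs},W^{cu}$ for the weak ones, and $W^c=W^{cc}$ for the orbit foliation. Their plaques are $C^\infty$ and vary continuously in the $C^\infty$ topology. An orbit equivalence takes small weak stable and weak unstable plaques into plaques of the same kind, so the ranks of the two splittings agree. Moreover
\[
h(g^tx)=\bar g^{\tau(x,t)}h(x),
\]
where $\tau$ is continuous, strictly increasing in $t$, and tends to $\pm\infty$ uniformly as $t\to\pm\infty$.

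Let $Q$ be a compact polyhedron, let $O\subset Q\times\R^k$ be open, and let $\phi\colon O\to\R^k$ be continuous with each $\phi_q=\phi(q,\cdot)$ injective. We call $\phi$ a \emph{family of embeddings}. It is \emph{regular} on a set if each $\phi_q$ is a $C^\infty$ local diffeomorphism there and all derivatives in the $\R^k$ variables are jointly continuous. We use the following parametrized form of the uniqueness of smooth structures in low dimensions.

\begin{theorem}[Kirby--Siebenmann, Burghelea--Lashof, Smale, Hatcher]\label{thm_KS}
Let $k\le3$. Let $U\subset\R^k$ be open, $C\subset U$ relatively closed, $K\subset U$ compact, and $\sigma$ a simplex. Let $\phi\colon\sigma\times U\to\R^k$ be a family of embeddings which is regular on $\partial\sigma\times U$ and on $\sigma\times U_0$, for some neighborhood $U_0$ of $C$. Then there is a continuous family $\theta_{q,r}$, $(q,r)\in\sigma\times[0,1]$, of homeomorphisms of $U$ with the following properties:
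\begin{itemize}
\item they are supported in a fixed compact subset of $U\setminus C$;
\item $\theta_{q,r}$ is the identity if $r=0$ or $q\in\partial\sigma$;
\item $\phi_q\circ\theta_{q,1}$ is regular on $\sigma\times V$, for some neighborhood $V$ of $K$.
\end{itemize}
\end{theorem}

We indicate how this is assembled from the literature. The family $\phi$ pulls back the standard smooth structure to a family of smooth structures on $U$. For $k\ne4$, the space of smooth structures on $U$ relative to $C$ is weakly equivalent to a space of sections of a bundle with fiber $\mathrm{Top}(k)/O(k)$; see \cite[Essay V]{KS77} and \cite{BL74}. This fiber is contractible for $k\le3$, by \cite{Sm59,Ha83} and \cite[Essay V, \S5]{KS77}. The resulting null-homotopy is realized by an isotopy because sliced concordance implies isotopy \cite[Essay II]{KS77}. The isotopy extension theorem \cite{EK71} makes the support compact.

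We need a version in which the sets are not products.

\begin{lemma}\label{lem_local}
Let $k\le3$, and let $\phi\colon O\to\R^k$ be a family of embeddings which is regular near a relatively closed set $C\subset O$. Let $K\subset O$ be compact. Then there is a homeomorphism $\theta$ of $O$, preserving the $Q$ coordinate and with compact support in $O\setminus C$, such that $\phi\circ\theta$ is regular near $K\cup C$.
\end{lemma}

\begin{proof}
Let $m=\dim Q$, and give $Q\times\R^k$ the maximum metric. Choose $\delta>0$ so small that the closed $(m+2)\delta$-neighborhood $K'$ of $K$ lies in $O$, and that $\phi$ is regular near every point of $K'$ within $(m+2)\delta$ of $C$. Triangulate $Q$ so that the closed star of every simplex has diameter less than $\delta/4$. For a simplex $\sigma$ of dimension $i$, pick $q_\sigma\in\sigma$, put $r_i=(m+1-i)\delta$, and set
\begin{align*}
U_\sigma&=\{y : d((q_\sigma,y),K)<r_i\},\\
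K_\sigma&=\{y : d((q_\sigma,y),K)\le r_i-\delta/2\},\\
C_\sigma&=\{y\in U_\sigma : d((q_\sigma,y),C)\le r_i\}.
\end{align*}
Then $U_\sigma\subset K_{\sigma'}$ for every proper face $\sigma'$ of $\sigma$.

We treat the simplices in order of increasing dimension. For each $\sigma$ we make $\phi$ regular on the product of $\sigma$ with a neighborhood of $K_\sigma$. We do so by precomposing with a homeomorphism which is the identity outside the product of the open star of $\sigma$ with a compact subset of $U_\sigma\setminus C_\sigma$. This change takes place in $K'$, at distance more than $r_i-\delta/4$ from $C$. It does not affect the simplices already treated.

When we reach $\sigma$, the current family is regular on $\partial\sigma\times U_\sigma$ by induction. The earlier changes over $\sigma$ come from its proper faces, so they took place at distance more than $r_i+3\delta/4$ from $C$. Hence the family is still regular on $\sigma\times U_0$, where
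\[
U_0=\{y\in U_\sigma : d((q_\sigma,y),C)<r_i+\delta/4\}.
\]
Theorem~\ref{thm_KS} now gives $\theta_{q,r}$ for $q\in\sigma$. Define it to be the identity for $q$ outside the open star of $\sigma$. By the homotopy extension property it extends to all $q\in Q$, as a family supported in the same compact subset of $U_\sigma\setminus C_\sigma$. Precomposition with $\theta_{q,1}$ completes the step.

The sets $\sigma\times K_\sigma$ cover the $\delta/8$-neighborhood of $K$, so the final family is regular near $K$. It has not been changed near $C$.
\end{proof}

\begin{proposition}\label{prop_leafwise}
For every $\eta>0$ there are continuous maps $k^s,k^c,k^u\colon\cM\to\bar\cM$ such that, for each $*\in\{s,c,u\}$:
\begin{enumerate}
\item $k^*(x)$ lies in the plaque $\bar W^{c*}_\eta(h(x))$;
\item $k^*$ is differentiable along the leaves of $W^*$, and $Dk^*|_{E^*}$ is continuous on $\cM$;
\item $Dk^*(E^*)\subset\bar E^{c*}$, and the $\bar E^*$-component of $Dk^*|_{E^*}$ is an isomorphism.
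\end{enumerate}
\end{proposition}

\begin{proof}
For $*=c$, take $\delta$ small and put
\[
k^c(x)=\bar g^{a(x)}h(x),\qquad a(x)=\frac1\delta\int_0^\delta\tau(x,t)\,dt .
\]
The derivative of $k^c$ along the flow is $\tau(x,\delta)/\delta>0$ times the generator of $\bar g^t$. The cases $*=s$ and $*=u$ are symmetric, so we treat the second. Let $k=\dim E^u$.

Cover $\bar\cM$ by finitely many flow boxes $B_j$, of size much smaller than $\eta$. Each has a smooth transversal $\Sigma_j$ and a projection $\pi_j\colon B_j\to\Sigma_j$ along the flow. Choose smooth maps $y_j\colon\Sigma_j\to\R^k$ which restrict to smooth embeddings on the plaques of $\bar W^{cu}\cap\Sigma_j$. The map $h$ sends a small plaque of $W^u$ into a plaque of $\bar W^{cu}$, and sends distinct points of it to distinct orbit segments. Thus $y_j\pi_jh$ is injective on small plaques of $W^u$.

Foliation charts for $W^u$ identify open subsets of $\cM$ with open subsets of $Q\times\R^k$. Here $Q$ is a polyhedron which accounts for the transverse directions and for $X$. Suppose that a homeomorphism $\Theta$ of $\cM$ moves each point a short distance inside its leaf of $W^u$. In such a chart, $y_j\pi_jh\Theta$ is a family of embeddings, and we call $\Theta$ \emph{regular} where this family is. The notion depends neither on the chart nor on $j$. Indeed, on a plaque of $\bar W^{cu}$ the maps $y_i\pi_i$ and $y_j\pi_j$ differ by a diffeomorphism that varies continuously with the plaque.

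Let $d=\dim\cM$. Cover $\cM$ by finitely many compact sets $K_a$, contained in very small open subsets $O_a$ of foliation charts. We can arrange that the $O_a$ fall into $d+1$ families, each consisting of pairwise disjoint sets. Start with $\Theta=\mathrm{id}$ and treat the sets one family after another. At step $a$, apply Lemma~\ref{lem_local} in $O_a$ to $y_j\pi_jh\Theta$, with $K=K_a$ and with $C$ the part in $O_a$ of the earlier compact sets. Then replace $\Theta$ by $\Theta\circ\theta$.

In this process a point is moved at most $d+1$ times, each time inside a plaque of some $O_a$. So, if the $O_a$ are small enough, $\Theta$ stays as close to the identity as we wish, and at each step $h\Theta(O_a)$ lies in some $B_j$. The final $\Theta$ is regular everywhere.

Now each map $k_j=\pi_jh\Theta$ satisfies (2) and (3) on its domain, and it remains to patch these maps along the flow. Write $k_j(x)=\bar g^{t_j(x)}h\Theta(x)$. The difference $t_i-t_j$ is the flow time from $\Sigma_j$ to $\Sigma_i$, evaluated at $k_j(x)$. It is therefore smooth along $W^u$, with continuous derivative. Let $\{\rho_j\}$ be a smooth partition of unity subordinate to the sets $(h\Theta)^{-1}(B_j)$, and put
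\[
k^u(x)=\bar g^{\sum_i\rho_i(x)t_i(x)}\,h\Theta(x)=\bar g^{\sum_i\rho_i(x)(t_i-t_j)(x)}\,k_j(x).
\]
The first expression gives (1), and the second gives (2) and (3).
\end{proof}

The strong foliations are only H\"older continuous in general, so convolution need not preserve derivatives along their leaves. We use the dynamics instead.

\begin{lemma}\label{lem_approx}
Each $k^*$ is a uniform limit of smooth maps $P^*\colon\cM\to\bar\cM$ such that $DP^*|_{E^*}$ converges uniformly to $Dk^*|_{E^*}$.
\end{lemma}

\begin{proof}
Embed $\bar\cM$ fiberwise in $X\times\R^N$ and use a tubular retraction. This reduces the statement to approximating a real function $\varphi$ with a continuous derivative along $W^*$. An approximation on one fiber remains one on nearby fibers, and such approximations can be patched by a partition of unity on $X$. So we may work on a single fiber $M$. We may also assume that $\varphi$ has compact support in a foliation box $B$, whose closure lies in a larger box $B'$.

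For $*=c$ the box is smooth and convolution works. By symmetry it remains to treat $*=u$.

Fix a smooth function $\chi\colon M\to[0,1]$, supported in $B$ and equal to $1$ on the support of $\varphi$. Let $\eps>0$. Say that a smooth function is \emph{good} at a point if it is $\eps$-close to $\varphi$ there, together with its derivative along $E^u$. On any one plaque we can approximate $\varphi$ by a smooth function and extend it to $M$. The extension is good near that plaque. By compactness there are smooth functions $\varphi_1,\dots,\varphi_n$ and $\delta>0$ with this property: for every plaque of $B'$, some $\varphi_j$ is good at all points of $B$ within $\delta$ of that plaque. We take $\delta$ smaller than the distance from $B$ to the complement of $B'$.

By the local product structure, $M$ has a finite open cover $\{R_a\}$ with continuous maps $\varpi_a$, each from $R_a$ to a single plaque of $W^u$, which move points a very short distance along $W^{cs}$. We can make this distance so short that, for all $t\ge0$, the map $g^t\varpi_ag^{-t}$ moves points by less than $\delta$. This map sends $g^t(R_a)$ continuously into one leaf of $W^u$, with its leaf topology. Hence each connected component of $B\cap g^t(R_a)$ lies within $\delta$ of a single plaque of $B'$. Label the component with an index $j$ such that $\varphi_j$ is good on it.

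Let $\{\lambda_a\}$ be a smooth partition of unity subordinate to $\{R_a\}$. Define $\chi_j$ on $B$ as the sum over $a$ of the functions $\lambda_a\circ g^{-t}$, each restricted to the components of $B\cap g^t(R_a)$ labelled $j$. The $\chi_j$ form a smooth partition of unity on $B$, and
\[
\sum_j\big\|d\chi_j|_{E^u}\big\|\le\sum_a\big\|d(\lambda_a\circ g^{-t})|_{E^u}\big\|\le1
\]
pointwise once $t$ is large. Put $\psi=\chi\sum_j\chi_j\varphi_j$. Then $\psi-\varphi=\chi\sum_j\chi_j(\varphi_j-\varphi)$. This difference and its derivative along $E^u$ are bounded by $(2+\|d\chi\|)\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_proof}

We give the proof for flows, and list the changes for diffeomorphisms at the end.

\medskip
\emph{Step 1: three incidence conditions.}
Fix smooth Riemannian metrics on the fibers, and smooth subbundles $F^s,F^u$ of $T\bar M$ close to $\bar E^s,\bar E^u$. For a small $r>0$ and $z\in\bar\cM$, define
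\begin{align*}
D^u(z)&=\{\bar g^t\exp_ze : e\in F^s_z,\ |e|<r,\ |t|<r\},\\
D^s(z)&=\{\bar g^t\exp_ze : e\in F^u_z,\ |e|<r,\ |t|<r\},\\
D^c(z)&=\{\exp_ze : e\in F^s_z\oplus F^u_z,\ |e|<r\}.
\end{align*}
Each $D^*(z)$ is an embedded disc whose tangent spaces are uniformly complementary to $\bar E^*$. Fix $r'\ll r$. Let $\eta\ll r'$ be as small as we please, and take maps $k^*$ from Proposition~\ref{prop_leafwise}.

Given smooth maps $P^*\colon\cM\to\bar\cM$, put
\[
Z^*=\{(x,y) : y\in D^*(P^*(x))\}.
\]
Over each point of $X$, this is a smooth submanifold of $M\times\bar M$ of codimension $\dim E^*$. A point of $Z^*$ has coordinates $(x,e,t)$, with no $t$ when $*=c$. We call $|e|$ its \emph{offset}.

\begin{lemma}\label{lem_Z}
There is $\nu>0$ with the following property. Suppose that $P^*$ and $DP^*|_{E^*}$ are $\nu$-close to $k^*$ and $Dk^*|_{E^*}$. Then at every point of $Z^*$ with offset at most $\nu$, both $E^*\oplus0$ and $0\oplus\bar E^*$ are complementary to $TZ^*$.
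\end{lemma}

\begin{proof}
For $0\oplus\bar E^*$ this is the transversality of the discs. Let $\xi\in E^*_x$ be a unit vector. Whether $(\xi,0)$ is tangent to $Z^*$ at $(x,e,t)$ depends only on $z=P^*(x)$, on $DP^*\xi$ and on $e$, and tangency is a closed condition on these data. When $e=0$ it says that $DP^*\xi\in T_zD^*(z)$.

This last condition fails with $k^*$ in place of $P^*$. For $*=u$, the vector $Dk^u\xi$ lies in $\bar E^{cu}\setminus\bar E^c$, whereas $T_zD^u(z)=F^s_z\oplus\bar E^c_z$ meets $\bar E^{cu}$ only in $\bar E^c$. The case $*=s$ is the same. For $*=c$, the vector $Dk^c\xi$ is a nonzero element of $\bar E^c$. The lemma follows by compactness and a count of dimensions.
\end{proof}

Take $\nu'\ll\min(\nu,\eta)$, and use Lemma~\ref{lem_approx} to choose the $P^*$ within $\nu'$ of the $k^*$, together with their derivatives along $E^*$. The points of $Z^*$ with offset at most $\nu$ and $|t|\le r/2$ form a compact set. So Lemma~\ref{lem_Z} gives a constant $K$ such that, at each of these points, every tangent vector $(\xi,\zeta)$ to $Z^*$ satisfies
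\begin{equation}\label{eq_Z}
|\zeta_*-A\xi_*|\le K\big(|\xi-\xi_*|+|\zeta-\zeta_*|\big).
\end{equation}
Here subscripts denote components in the Anosov splittings, and $A\colon E^*\to\bar E^*$ is an isomorphism, depending on the point, with $\|A^{\pm1}\|\le K$. All choices so far are now fixed. Only a large time $T$ remains to be chosen, and the constants below do not depend on it.

\medskip
\emph{Step 2: the map $H$.}
Let $x\in\cM$, and put $\tau_\pm=\tau(x,\pm T)$. The center of the disc $D^u(P^u(g^Tx))$ is within $2\eta$ of $h(g^Tx)$. So this disc meets the local strong unstable manifold of $h(g^Tx)$ in a single point $q$. Let $\Delta^u(x)$ be the component containing $\bar g^{-\tau_+}q$ of
\[
\bar g^{-\tau_+}D^u(P^u(g^Tx))\cap B(h(x),r').
\]
The inclination lemma gives two facts as $T\to\infty$, uniformly in $x$:
\begin{itemize}
\item $\Delta^u(x)$ converges in the $C^1$ topology to the plaque of $\bar W^{cs}$ through $h(x)$;
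\item $\bar g^{\tau_+}\Delta^u(x)$ shrinks to an orbit segment through $q$.
\end{itemize}
Define $\Delta^s(x)$ in the same way from $D^s(P^s(g^{-T}x))$ and $\tau_-$. It converges to the plaque of $\bar W^{cu}$ through $h(x)$.

The two limit plaques and the disc $D^c(P^c(x))$ meet transversely in one point. That point lies on the local orbit of $h(x)$, at distance $O(\eta)$ from $h(x)$. For large $T$ we can therefore define $H(x)$ by
\[
\{H(x)\}=\Delta^u(x)\cap\Delta^s(x)\cap D^c(P^c(x)),
\]
and $d(H(x),h(x))=O(\eta)$. By construction, $y=H(x)$ satisfies
\begin{equation}\label{eq_bvp}
(g^Tx,\bar g^{\tau_+}y)\in Z^u,\qquad(g^{-T}x,\bar g^{\tau_-}y)\in Z^s,\qquad(x,y)\in Z^c.
\end{equation}

The times $\tau_\pm$ depend only continuously on $x$. But $D^u$ and $D^s$ are unions of orbit segments, so \eqref{eq_bvp} still holds near any given $x_0$ if we freeze $\tau_\pm$ at their values at $x_0$. The equations are then smooth, and they are nondegenerate in $y$ because the three discs meet transversely. By the implicit function theorem and the uniqueness of the intersection point, $H$ is smooth.

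We claim that \eqref{eq_Z} applies at the three points in \eqref{eq_bvp}. Their $t$ coordinates are $O(\eta)$, so we only have to bound their offsets.

The points $q$ and $k^u(g^Tx)$ lie on the same plaque of $\bar W^{cu}$, and $P^u(g^Tx)$ is within $\nu'$ of $k^u(g^Tx)$. This plaque is flow invariant locally and is uniformly transverse to $\exp F^s$. Hence the offset of $(g^Tx,q)$ is $O(\nu')$. Since $\bar g^{\tau_+}H(x)$ approaches the local orbit of $q$, the first point in \eqref{eq_bvp} has offset $O(\nu')+o(1)$ as $T\to\infty$. The second point is symmetric. For the third, $H(x)$ approaches the local orbit of $h(x)$, which contains $k^c(x)$ and so passes within $\nu'$ of $P^c(x)$. All three offsets are thus at most $\nu$ for large $T$.

\medskip
\emph{Step 3: the derivative of $H$.}
Let $v\in T_xM$ and $w=DH(v)$. Differentiating \eqref{eq_bvp} with $\tau_\pm$ frozen and applying \eqref{eq_Z}, we obtain
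\begin{align}
|D\bar g^{\tau_+}w_u-A_u\,Dg^Tv_u|&\le K\big(|Dg^Tv_{cs}|+|D\bar g^{\tau_+}w_{cs}|\big),\label{eq_u}\\
|D\bar g^{\tau_-}w_s-A_s\,Dg^{-T}v_s|&\le K\big(|Dg^{-T}v_{cu}|+|D\bar g^{\tau_-}w_{cu}|\big),\label{eq_s}\\
|w_c-A_c\,v_c|&\le K\big(|v_{su}|+|w_{su}|\big),\label{eq_c}
\end{align}
with $\|A_*^{\pm1}\|\le K$.

Let $\eps=\eps(T)$ be such that both flows, run forward for time at least $\min(T,|\tau_\pm|)$, contract stable vectors by a factor $\eps$ and expand unstable vectors by a factor $\eps^{-1}$. We can take $\eps\to0$ as $T\to\infty$.

Suppose that, for each $*\in\{s,c,u\}$, at least one of $v_*$ and $w_*$ vanishes. Put $m_*=|v_*|+|w_*|$. The left side of \eqref{eq_u} is then at least $m_u/(K\eps)$. Its right side is at most a constant times $m_c+m_s$, because the forward flows are bounded on the weak stable bundles. Treating \eqref{eq_s} and \eqref{eq_c} in the same way, we find a constant $K_1$ with
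\[
m_u\le K_1\eps\,(m_c+m_s),\qquad m_s\le K_1\eps\,(m_c+m_u),\qquad m_c\le K_1(m_s+m_u).
\]
For large $T$ these inequalities force $m_s=m_c=m_u=0$, and so $v=0$.

This applies whenever $v\in E^I$ and $DH(v)\in\bar E^{\{s,c,u\}\setminus I}$. The choice $I=\{s,c,u\}$ shows that $H$ is a local diffeomorphism on each fiber, hence a covering. For small $\eta$ it is homotopic to the homeomorphism $h$, so it is a diffeomorphism. The other choices of $I$ show that it is transverse. Since $\eta$ was arbitrarily small, this proves (1) and (2).

\medskip
For Anosov diffeomorphisms, omit $E^c$, $k^c$, $D^c$ and the coordinate $t$, and take $\tau_\pm=\pm T$ with $T$ an integer. In Proposition~\ref{prop_leafwise} the maps $\pi_j$ are the identity and $k^u=h\Theta$. The rest of the argument is unchanged, and it proves (3).\qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor_bundles}]
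For $b\in X$, let $\mathcal P_b$ be the set of orbit equivalences $M_b\to\bar M_b$, where $h$ is identified with $x\mapsto\bar g_b^{a(x)}h(x)$ for continuous $a$. The function $a$ relating two equivalent maps is unique, because non-periodic orbits are dense.

By structural stability, an orbit equivalence over $b$ extends to a continuous family over a neighborhood of $b$. By expansivity \cite{BW72}, two such families which are equivalent over $b$ are equivalent over nearby points, through a function $a$ that is jointly continuous. So the sets $\mathcal P_b$ form a covering space of $X$. The same construction, with one of the two bundles taken to be a product, defines the monodromy. The hypothesis on monodromies says exactly that our covering has a section.

Choose a finite open cover $\{U_i\}$ of $X$ and continuous families $h_i$ representing this section over $U_i$. On overlaps we have $h_j=\bar g^{a_{ij}}h_i$, and the $a_{ij}$ form a cocycle. Let $\{\rho_j\}$ be a partition of unity subordinate to the cover, and put
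\[
h=\bar g^{\sum_j\rho_ja_{ij}}\,h_i\quad\text{over }U_i.
\]
This does not depend on $i$. In the time parameter of an orbit, $h$ is a convex combination of increasing homeomorphisms of $\R$. On a periodic orbit, all of them intertwine the same pair of periods. Hence $h$ maps each orbit bijectively onto its image under $h_i$, and it is an orbit equivalence on each fiber. Theorem~\ref{thm_main}(2) now gives an isomorphism of smooth bundles.

It remains to check that the monodromy is trivial in the two special cases. This is clear in case (1). In case (2) it is established in the proof of \cite[Theorem 4.2]{FG16}, as recalled in \cite[Section 3]{BG}. There the structure group is reduced to a group of self orbit equivalences homotopic to the identity. These preserve every orbit, and they are joined to the identity through self orbit equivalences \cite[Lemma 4.11]{FG16}.

For diffeomorphisms, the conjugacies given by structural stability are locally unique. They form the covering space directly, and we apply Theorem~\ref{thm_main}(3) to a section.
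\end{proof}

\begin{rem}
In \cite{FG16,BG} the fiberwise flows are only required to vary continuously in the $C^1$ topology. A $C^1$-small perturbation, patched by a partition of unity on $X$, makes them vary continuously in the $C^\infty$ topology and does not change the monodromy. So Corollary~\ref{cor_bundles} also holds with that definition.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor_exotic}]
(1) By the theorem of Franks and Manning \cite{Fr69,Ma74}, an Anosov diffeomorphism of a manifold homeomorphic to an infranilmanifold is topologically conjugate to a hyperbolic affine map of that infranilmanifold. Theorem~\ref{thm_main}(3) approximates the conjugacy by a diffeomorphism. In dimension four the hypothesis on the ranks always holds.

(2) The geodesic flow of a negatively curved $4$-manifold has $\dim E^s=\dim E^u=3$. Isomorphic fundamental groups give orbit equivalent geodesic flows \cite{Gr00}, and Theorem~\ref{thm_main}(1) applies. For a homotopically trivial negatively curved bundle, the proof of \cite[Theorem 1.5]{FG16} constructs a trivialization of the fiberwise unit tangent bundle by orbit equivalences. We apply Theorem~\ref{thm_main}(2) to it.
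\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_dynamics}]
(1) Let $H$ be a transverse diffeomorphism isotopic to the given self orbit equivalence; see Remark~\ref{rem_isotopy}. The image under $DH$ of a narrow cone field around $E^u$ stays uniformly away from $E^{cs}$. So, for large $t$, the map $g^tH$ sends this cone field strictly into itself and expands its vectors. In the same way $DH^{-1}(E^s)$ is transverse to $E^{cu}$, so $g^{-t}H^{-1}$ preserves and expands a cone field around $E^s$. The latter map is conjugate to the inverse of $g^tH$. By the cone criterion, $g^tH$ is partially hyperbolic with one-dimensional center, and it is isotopic to $H$.

(2) The mapping tori of $f$ and $\bar f$ are bundles over the circle, with fiberwise Anosov diffeomorphisms $f$ and $\bar f$. The conjugacy induces a fiberwise conjugacy between them. The construction of Section~\ref{sec_proof} gives a continuous family of transverse diffeomorphisms $H_t\colon M\to\bar M$, $t\in\R$, with
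\[
H_{t+1}\circ f=\bar f\circ H_t .
\]
For $t\in[0,1]$ they satisfy \eqref{eq_u} and \eqref{eq_s}, with $E^c=0$ and with a constant independent of $T$. We first show that, if $T$ is large, then for all $j\ge0$ and $\theta,\theta'\in[0,1]$,
\begin{equation}\label{eq_comp}
D\big(H_{\theta'}^{-1}\bar f^jH_\theta\big)(E^u)\cap E^s=0
\qquad\text{and}\qquad
D\big(H_{\theta'}f^jH_\theta^{-1}\big)(\bar E^u)\cap\bar E^s=0.
\end{equation}

For $w\in T\bar M$ put $U(w)=|D\bar f^Tw_u|$ and $S(w)=|D\bar f^{-T}w_s|$. Below, $C$ denotes constants independent of $T$ and $j$. Let $v\in E^u$ and $w=DH_\theta(v)$. Then \eqref{eq_u} and \eqref{eq_s} give
\[
|Df^Tv|\le C\big(U(w)+\eps^2S(w)\big),\qquad
S(w)\le C\eps^2\big(|Df^Tv|+U(w)\big).
\]
Hence $S(w)\le C\eps^2U(w)$. Symmetrically, $U(w')\le C\eps^2S(w')$ for all $w'\in DH_{\theta'}(E^s)$.

Suppose now that $w'=D\bar f^jw$ with $j\ge0$. Then $U(w)\le C\,U(w')$ and $S(w')\le C\,S(w)$. Combining the four inequalities gives $U(w)\le C\eps^4U(w)$. For large $T$ we get $U(w)=0$, then $S(w)=0$, and so $w=0$. This proves the first half of \eqref{eq_comp}. The second half follows in the same way, since \eqref{eq_u} and \eqref{eq_s} are symmetric in $v$ and $w$ up to a constant. We now fix $T$.

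Consider the path
\[
F_t=H_0^{-1}H_tf^N,\qquad 0\le t\le N,
\]
which runs from $f^N$ to $H_0^{-1}\bar f^NH_0$. Write $t=j+\theta$ with $j$ a nonnegative integer and $\theta\in[0,1]$, and put $i=N-j$. Then
\[
F_t=H_0^{-1}\bar f^jH_\theta f^i .
\]
The cone argument of (1) shows the following. If $G$ ranges over a compact family of diffeomorphisms with $DG(E^u)\cap E^s=0$, then $Gf^n$ is Anosov for all large $n$, uniformly in $G$. Since $H_0$ and the $H_\theta$ are transverse, it also gives $n_0$ such that $F_t$ is Anosov whenever $i,j\ge n_0$.

If $j<n_0$, then $F_t=Gf^i$, where $G=H_0^{-1}\bar f^jH_\theta$ lies in a compact family satisfying \eqref{eq_comp}. If $i<n_0$, then $F_t$ is conjugate to $G\bar f^j$, where $G=H_\theta f^iH_0^{-1}$ again lies in a compact family satisfying \eqref{eq_comp}. In both cases $F_t$ is Anosov once $N$ is large. So the whole path consists of Anosov diffeomorphisms, and we take $H=H_0$.
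\end{proof}

\end{document}
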